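\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\LIP}{\mathrm{LIP}}
\newcommand{\QC}{\mathrm{QC}}

\begin{document}

\title{Sullivan's theorem for Heisenberg three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

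\begin{abstract}
We show that every oriented topological $3$-manifold has an atlas of Heisenberg charts with bilipschitz transition maps, and that every orientation preserving homeomorphism between manifolds with such atlases can be approximated by locally bilipschitz ones. The same holds for quasiconformal atlases. As a consequence, every bilipschitz Heisenberg $3$-manifold is equivalent to a smooth contact manifold, whose contact structure may be chosen at will, and the quasi-isometry group of the complex hyperbolic plane is simple.

In higher dimensions we reduce the corresponding theorem to a statement about a single overtwisted ball. We prove that statement only in dimension three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the bilipschitz Heisenberg manifolds of Kleiner, M\"uller and Xie \cite{KMX}, that is, the spaces which are locally bilipschitz to a Heisenberg group with its Carnot--Carath\'eodory distance. By \cite{KMX} each of them carries a natural complex of differential forms, the Rumin flat complex. This raises two basic questions. Which manifolds occur? How much of a contact structure can be recovered from its metric?

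For Lipschitz and quasiconformal manifolds modelled on $\R^m$ the answer is Sullivan's theorem \cite{Sul,TV}: if $m\neq4$, every topological $m$-manifold has such a structure, and only one. It fails when $m=4$ \cite{DS}. For the Heisenberg model one might expect rigidity, since a smooth bilipschitz map must preserve the contact structure. Pansu and Tripaldi \cite{PT} have used \cite{KMX} to distinguish some noncompact contact manifolds up to global quasiconformal equivalence, and in the symplectic analog there are obstructions to existence \cite{Jok}. We prove that Sullivan's theorem nevertheless holds for the first Heisenberg group.

Let $\H_n$ be the $n$-th Heisenberg group, identified with $\R^{2n+1}$ by exponential coordinates. It has contact form $\theta$, dilations $\delta_r$ and Carnot--Carath\'eodory distance $d$, and is oriented by $\theta\wedge(d\theta)^n$. Manifolds are second countable and have no boundary, and embeddings between manifolds of equal dimension are open. An embedding between open subsets of $\H_n$ is $\LIP$ if it is locally bilipschitz, and $\QC$ if its metric dilatation is locally bounded. We write $\CAT$ for either class. A {\bf $\CAT$ Heisenberg manifold} is a manifold with an atlas of charts in $\H_n$ whose transition maps are $\CAT$. Darboux charts make every contact manifold an example.

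When $n$ is odd, all graded automorphisms of $\H_n$ have positive determinant. By Pansu's differentiability theorem \cite{Pan}, $\CAT$ embeddings then preserve orientation, so $\CAT$ Heisenberg manifolds are oriented. Our main result is that for $n=1$ nothing else is remembered.

\begin{theorem}\label{thm_main}~
\begin{enumerate}
\item Every oriented topological $3$-manifold has a $\CAT$ Heisenberg structure inducing its orientation.
\item Let $h:M\to M'$ be an orientation preserving homeomorphism between $\CAT$ Heisenberg $3$-manifolds, which is $\CAT$ near a closed set $C$, possibly empty. Fix a metric on $M'$ and a continuous function $\eps:M\to(0,\infty)$. Then there is a $\CAT$ homeomorphism $h':M\to M'$ with $h'=h$ near $C$ and $\dist(h'(p),h(p))<\eps(p)$ for all $p$.
\end{enumerate}
\end{theorem}

No smoothness of the atlases is assumed, so the theorem includes a smoothing statement.

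\begin{corollary}\label{cor_smoothing}
Every $\CAT$ Heisenberg $3$-manifold $M$ is $\CAT$ homeomorphic to a smooth contact manifold. One may take any positive contact structure on any smoothing of $M$. Two compact metric spaces which are locally bilipschitz to $\H_1$ are bilipschitz equivalent if and only if there is an orientation preserving homeomorphism between them.
\end{corollary}

Thus in dimension three any bilipschitz invariant of closed manifolds built from the Rumin flat complex depends only on the oriented topological type. Applying the quasiconformal case to the sphere at infinity gives the following.

\begin{corollary}\label{cor_simple}
The quasi-isometry group of the complex hyperbolic plane is simple.
\end{corollary}

By contrast, the isometry group of the complex hyperbolic plane has a subgroup of index two, and so does the quasi-isometry group of each real hyperbolic space.

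We now turn to general $n$, and consider the following statement.

\medskip\noindent
$(\mathrm O_n)$\quad \emph{There is an overtwisted cooriented contact manifold $\mathcal Y$ and a $\LIP$ homeomorphism $\mathcal Y\to\H_n$ which is a contactomorphism outside a compact set.}
\medskip

\begin{theorem}\label{thm_reduction}
Let $n\geq1$. If $(\mathrm O_n)$ holds, then both parts of Theorem~\ref{thm_main} hold in dimension $2n+1$, with the conditions on orientation omitted when $n$ is even. Conversely, part (2) for $\LIP$ implies $(\mathrm O_n)$.
\end{theorem}

We prove $(\mathrm O_1)$ in Section~\ref{sec_ball}. We do not prove $(\mathrm O_n)$ for $n\geq2$, so in dimensions five and higher the analog of Sullivan's theorem is obtained only conditionally. The passage from smooth to arbitrary atlases rests on the next result, which is unconditional in all dimensions.

\begin{theorem}\label{thm_deformation}
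Let $U\subset\H_n$ be open, $K\subset U$ compact, and $\eps>0$. There is $\eta>0$ with the following property. If $f:U\to\H_n$ is a $\CAT$ embedding which moves points by less than $\eta$, then some $\CAT$ homeomorphism of $\H_n$ agrees with $f$ near $K$, is supported in $U$, and moves points by less than $\eps$.
\end{theorem}

The overall scheme, deformation plus local approximation, is Sullivan's, and the finiteness arguments are in the spirit of \cite{TV}. Sullivan proved the Euclidean form of Theorem~\ref{thm_deformation} by running Kirby's torus trick with a closed hyperbolic manifold. We use instead a contact immersion obtained from Gromov's $h$-principle, together with the wrapping device of \cite{EK}. The proof of $(\mathrm O_1)$ is a shrinking argument in the tradition of Bing \cite{Bin}, carried out by contactomorphisms and with bounded geometry. Local approximation then comes from the classification of overtwisted contact structures \cite{Eli,BEM}.

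\section{Embeddings close to the identity}

In this section we prove Theorem~\ref{thm_deformation}. We use the Kor\'anyi gauge $|\cdot|$ and its distance, which is comparable to $d$.

The {\bf constant} of a $\LIP$ embedding is the supremum of the pointwise Lipschitz constants of the map and its inverse. The constant of a $\QC$ embedding is the supremum of its metric dilatation. Constants of compositions and inverses are controlled by those of the factors; for $\QC$ this is because the maps are quantitatively locally quasisymmetric \cite{KR,HK}. Since $d$ is geodesic, an embedding with finite $\LIP$ constant is locally bilipschitz.

\subsection*{Filling in a sphere}

\begin{lemma}\label{lem_fill}
Given $a,\eps>0$ there is $\eta>0$ such that the following holds. Let $f$ be a $\CAT$ embedding of the shell $\{e^{-a}<|p|<e^a\}$ which moves points by less than $\eta$. Then there is a $\CAT$ embedding of the ball $\{|p|<e^a\}$ which equals $f$ where $|p|\geq e^{-a/32}$ and moves points by less than $\eps$. Its constant is bounded in terms of $n$, $a$ and the constant of $f$.
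\end{lemma}

\begin{proof}
Put $t=\log|p|$, $b=a/4$ and $\tau=\delta_{e^b}$. Cutting off the contact Hamiltonian of the dilation flow gives contactomorphisms $\rho_\pm$, supported in $\{-b/2<\pm t<2b\}$, with $\rho_\pm=\tau^{\pm1}$ on $\{|t|\leq b/4\}$. Let
\[
c_\pm=\rho_\pm\circ(f\rho_\pm^{-1}f^{-1}),
\]
where the second factor is extended by the identity. For small $\eta$ these homeomorphisms are close to the identity, and $c_\pm$ is the identity where $\pm t\leq-3b/4$. Also $c_\pm f=\rho_\pm f\rho_\pm^{-1}$. Hence $F=c_-c_+f$ satisfies
\[
F=\tau^{\pm1}f\tau^{\mp1}\quad\text{on }\{|t\mp b|\leq b/8\}.
\]
So $F|_{\{|t|\leq b\}}$ extends to a map $G$ of $\H_n\setminus\{0\}$ which commutes with $\tau^2$. This map is injective on each of a family of overlapping shells, and it moves $p$ by a small multiple of $|p|$. It is therefore an embedding, and setting $G(0)=0$ keeps its constant under control. The map $\tau^{-1}G\tau$ equals $f$ on $\{|t|\leq b/8\}$. Use it where $t\leq0$, and use $f$ where $t\geq0$.
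\end{proof}

\subsection*{Lifting by a contact immersion}

A {\bf formal contact immersion} is a smooth map together with a bundle isomorphism covering it, which preserves the contact hyperplanes and their conformal symplectic structures. It is {\bf holonomic} where the bundle map is the differential. We use Gromov's local $h$-principle in relative form \cite[3.4.3]{Gro}, \cite[\S\S15.2, 16.1]{EM}. Let $A$ be a compact polyhedron of positive codimension in the source, and let a formal contact immersion be holonomic near a closed set $E$. Then near $A$ it is homotopic to a holonomic one, by a homotopy fixed near $A\cap E$. Cutting off this homotopy close to $A$ makes it global and fixed near $E$.

\begin{proof}[Proof of Theorem~\ref{thm_deformation}]
Choose an open set $\Omega$ with $K\subset\Omega\Subset U$. Let $\Gamma\subset\H_n$ be a lattice such that $\delta_2\Gamma\subset\Gamma$ and the open unit balls centered on $\Gamma$ cover $\H_n$. Put $\Gamma_k=\delta_{2^{-k}}\Gamma$. For a large integer $k_0$ and $p\in\Omega$ let
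\[
r(p)=\min\bigl(2^{-k_0},\dist(p,\partial\Omega)/100\bigr).
\]
Let $\B$ consist of the balls $B=B(\gamma,2^{-k})$, $\gamma\in\Gamma_k$, which contain a point $p\in\Omega$ with $r(p)/2<2^{-k}\leq r(p)$. They cover $\Omega$. Call $B$ and $B'$ neighbors if $5B$ meets $5B'$. Neighbors have comparable radii, so $\B$ can be colored with $N=N(n)$ colors in such a way that distinct neighbors get different colors.

Let $c_B\in\Gamma_{k_0}$ be a point nearest to $\gamma$, and define similarities
\[
\varphi_B(q)=\gamma\,\delta_{2^{-k}}q,\qquad \psi_B(q)=c_B\,\delta_{2^{-k_0}}q .
\]
As $B,B'$ range over neighbors, only finitely many maps $\varphi_B^{-1}\varphi_{B'}$ and $\psi_B^{-1}\psi_{B'}$ occur. We say that a subset of $\Omega$, or a map or formal map to $\H_n$, has {\bf finite type} if only finitely many objects arise from restricting it to the balls $2B$ and reading it in the charts $\varphi_B$, $\psi_B$.

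\emph{Step 1: the immersion.} Let $\{\chi_B\}$ be the partition of unity obtained by normalizing the copies $\chi\circ\varphi_B^{-1}$ of one bump function, positive on the unit ball and supported in the ball of radius $2$. Similarities are affine in exponential coordinates. Consider the map $\sum\chi_B\,\psi_B\varphi_B^{-1}$, and cover it by the bundle map which in left invariant frames is the dilation by $\sum\chi_B2^{k-k_0}$. This is a formal contact immersion of finite type. Let $C$ be the union of the closed balls of $\B$ which meet $K$. For large $k_0$ the formal immersion is the identity, with its differential, near $C$.

Let $\B'$ consist of the balls whose closures miss $K$. We go through the colors in turn. For each $B\in\B'$ of the current color, apply the $h$-principle along $\partial B$, relative to $C$ and the spheres already treated, with support in $2B$. As target take a ball about $c_B$ of radius $R\,2^{-k_0}$ which contains the image of $2B$; here $R$ depends only on $n$ and the color. Make the same choice whenever the data look the same in the charts. This preserves finite type.

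We obtain a contact immersion $\beta$ of finite type, defined on a finite type neighborhood of
\[
\Sigma=C\cup\bigcup_{B\in\B'}\partial B .
\]
It is the identity near $C$ and moves points by $O(2^{-k_0})$. Fix $k_0$ so large that its image is relatively compact in $U$ and $2^{-k_0}$ is much smaller than $\eps$.

\emph{Step 2: the lift.} By finite type there is $s>0$ such that for $p\in\Sigma$ the map $\beta$ is defined and injective on $B(p,4s\,r(p))$, and is uniformly bilipschitz there when read in the charts. So for small $\eta$ the branch of $\beta^{-1}f\beta$ closest to the identity is a well defined map $g$ on $\bigcup_{p\in\Sigma}B(p,s\,r(p))$. It equals $f$ near $C$, and
\begin{enumerate}
\item $\dist(g(p),p)\leq\eta'r(p)$, where $\eta'\to0$ as $\eta\to0$;
\item $g$ is injective on balls whose radius is a fixed multiple of $r$, and has finite $\CAT$ constant.
\end{enumerate}
For small $\eta'$ these two properties imply that $g$ is an embedding.

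\emph{Step 3: filling.} Go through the colors again. For each $B\in\B'$ of the current color, apply Lemma~\ref{lem_fill} in the chart $\varphi_B$ to a shell about $\partial B$, and redefine $g$ on all of $B$ by the result. Since $g$ is unchanged near $\partial B$, properties (1) and (2) persist with new constants. After $N$ steps $g$ is defined on $\Omega$, and still equals $f$ near $K$.

Extend $g$ by the identity. For small $\eta$ we have $\dist(g(q),q)\leq\dist(q,\partial\Omega)/100$ on $\Omega$. Thus $g$ is a homeomorphism of $\H_n$, and it changes distances from a point outside $\Omega$ by at most one percent. Its constant is therefore finite.
\end{proof}

\section{An overtwisted ball which is bilipschitz standard}\label{sec_ball}

In this section we prove $(\mathrm O_1)$. We first describe a way of cutting out and regluing a solid torus which makes a contact structure overtwisted. We then show that the gluing map extends to a bilipschitz map of the solid torus.

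\subsection*{The strip and its complement}

Consider the unit cotangent bundle of the plane, with coordinates $(x,y,t)$ and contact form
\[
\alpha=\cos t\,dx+\sin t\,dy .
\]
The contact planes are spanned by $T=\partial_t$ and $Y=-\sin t\,\partial_x+\cos t\,\partial_y$. Let $g_0$ be the metric making these orthonormal. With $R=\cos t\,\partial_x+\sin t\,\partial_y$, the contact vector field with Hamiltonian $H$ is
\begin{equation}\label{eqn_ham}
H\,R-(YH)\,T+(TH)\,Y .
\end{equation}
Put
\[
\V=\{|t|<\pi\},\qquad P=\{y=0,\ |t|\leq\pi/2\}.
\]

For an increasing diffeomorphism $G$ of $\R$, let $L_G$ be the contactomorphism induced by $(x,y)\mapsto(G(x),G'(x)y)$. Along $\{y=0\}$ it preserves $t$ and multiplies $\alpha$ by $G'$. We write $S_\nu$ for $L_G$ when $G(x)=\nu x$. Let $Z^s$ be the contact flow induced by $(x,y)\mapsto(x,e^{-s}y)$. It commutes with every $L_G$ and is generated by $-y\partial_y+\sin t\cos t\,\partial_t$, so it attracts all of $\V$ to the strip $P$.

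The $x$-translations and $Z^s$ define a free proper action of $\R^2$ on $\V\setminus P$, whose orbit space is a circle. Their Hamiltonians form a nonvanishing vector $(\cos t,-y\sin t)$. Dividing $\alpha$ by its length gives an invariant contact form. By the contact condition its argument $\phi$ is a covering of the circle by the orbit space. This covering has two sheets, because $\cos t$ vanishes on four orbits. A section of the action gives coordinates $(\bar x,\tau,\phi)\in\R^2\times\R/4\pi\Z$ in which the invariant form is
\[
\cos\phi\,d\bar x+\sin\phi\,d\tau+\beta(\phi)\,d\phi .
\]
Every periodic function can be written as $f_1'\cos\phi+f_2'\sin\phi$ with $f_1,f_2$ periodic, so a change of section makes $\beta=0$. Then
\[
\sigma(\bar x,\tau,\phi)=(\bar x,\tau,\phi+\pi)
\]
is a contactomorphism of $\V\setminus P$. It reverses the coorientation, and commutes with $x$-translations and with $Z^s$.

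Let $V^+\supset V\supset V^-$ be the unions of $P$ with $\{\tau\geq-1\}$, $\{\tau\geq0\}$ and $\{\tau\geq1\}$. Each is the product of the $x$-axis with a compact disk. We write $V/p\Z$ for the quotient by the $x$-translations in $p\Z$.

\begin{proposition}\label{prop_extension}
There is a homeomorphism $f$ of the solid torus $V/\Z$ which agrees with $\sigma$ near the boundary, such that $f$ and $f^{-1}$ have bounded pointwise Lipschitz constants for the Carnot--Carath\'eodory distance.
\end{proposition}

\begin{proof}[Proof of $(\mathrm O_1)$, assuming Proposition~\ref{prop_extension}]
The map
\[
(x,y,t)\mapsto(x',u,z)=(x-t,\ e^y\cos t,\ e^y\sin t)
\]
embeds $\V/\Z$ in $\R/\Z\times\R^2$ and pulls $u\,dx'+dz$ back to $e^y\alpha$. Take a disk $D\subset\R^2$ so large that $\R/\Z\times D$ contains $V^+/\Z$. After rescaling $(u,z)$, this solid torus embeds in $\H_1$ as a neighborhood of a Legendrian knot. Form $\mathcal Y$ by removing the interior of $V/\Z$ from $\H_1$ and gluing it back by $\sigma$. The identity on the complement and $f$ on $V/\Z$ define a $\LIP$ homeomorphism $\mathcal Y\to\H_1$.

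It remains to find an overtwisted disk. The modified copy of $\R/\Z\times D$ is a circle bundle over a disk, with an invariant contact form $u\,dx'+\beta$, where now $u$ and $\beta$ are defined on the base. Before the modification the curve $\{u=0\}$ was the $z$-axis, which crossed the cross-section of $V$ in two arcs. The map $\sigma$ permutes the four endpoints of these arcs cyclically, so afterwards they are paired in the other way. Hence $\{u=0\}$ now consists of a circle $\Gamma_0$ and an arc.

In the region between them $d(\beta/u)$ is an area form. Consider simple loops $c$ in this region which surround $\Gamma_0$. As $c$ approaches $\Gamma_0$, the integral $\int_c\beta/u$ tends to infinity in absolute value. By Stokes' theorem it moves in the opposite direction as $c$ expands, and it does so without bound, since the area near the arc is infinite. So it vanishes for some $c$. This loop lifts to a Legendrian knot which bounds a section of the bundle over a disk. Along the knot $\partial_{x'}$ is transverse both to this disk and to the contact planes. Thus we have a Legendrian unknot with Thurston--Bennequin number zero, and $\mathcal Y$ is overtwisted.
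\end{proof}

\subsection*{Folding the strip}

An embedding has {\bf periods} $(p',p)$ if it conjugates $x$-translation by $p'$ to $x$-translation by $p$. Distances, derivatives and $\nabla$ refer to the coordinates $(x,y,t)$. The {\bf horizontal differential} of a contact embedding is the matrix of its differential in the frame $T,Y$.

We will use Giroux's lemma that the characteristic foliation determines the germ of a contact structure along a surface \cite{Gir}, \cite[\S2.5]{Gei}. Let $F$ be a periodic embedding of a slightly wider strip than $P$ into a contact $3$-manifold, which pulls the contact form back to a positive multiple of $\cos t\,dx$. Then $F$ extends to a contact embedding of a neighborhood of $P$. The proof by Moser's method works relatively, equivariantly and with parameters. In particular, a path of such maps $F$ lifts to a path of extensions with prescribed coorientation preserving endpoints.

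The next lemma folds $P$ into a thin ribbon which zigzags across the original strip. What matters is that $K$ does not depend on $\rho$.

\begin{lemma}\label{lem_fold}
There is a constant $K$ such that for every $\rho>0$ there is a contact embedding $A:V^+\to\V$ with periods $(q,\delta)$, where $q\geq1$ and $\delta<\rho$, with the following properties.
\begin{enumerate}
\item Near $P$, the map $A$ is isotopic to $S_{\delta/q}$ through contact embeddings into $\V$ with the same periods.
\item Its horizontal differential $D$ satisfies $|D|\,|D^{-1}|\leq K$ and $|\nabla D|\leq K|D|$.
\item Its image lies within distance $\rho$ of $P$, and $|dA|\leq\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates
\[
z=x\cos t+y\sin t,\qquad s=-x\sin t+y\cos t
\]
identify $\V$ with the jet space $J^1((-\pi,\pi))$, with $\alpha=dz-s\,dt$. Here $T=\partial_t+s\partial_z-z\partial_s$ and $Y=\partial_s$. Translation of $x$ by $\delta$ adds the jet of $\delta\cos t$, and $P$ is swept out by the jets of the functions $x\cos t$. We first build a ribbon in an auxiliary jet space with coordinates $(t',s',z')$.

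\emph{Step 1: a moving bump.} For $\ell\geq1$ let $\gamma=\gamma_\ell$ be the triangle wave with slopes $\pm1$, range $[-\ell,\ell]$ and period $q=4\ell$, having a minimum at $0$, smoothed by a fixed even mollifier supported in $[-\frac12,\frac12]$. For $0\leq\ell\leq1$ put $\gamma_\ell=\ell\gamma_1$ and $q=4$. Let $\varphi(t')=\exp(-1/(1-t'^2))$ on $(-1,1)$, and zero elsewhere. Let $\psi$ be an even cutoff which equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Put $u=\varphi-\eps\psi$, and define $a\in(0,1)$ by $\varphi(a)=\eps$.

For an interval $I$ of positive length write
\[
U_I(t')=\int_Iu(t'-\gamma(x))\,dx=\Phi(t')-\eps\Psi(t'),
\]
where $\Phi,\Psi$ are the corresponding integrals of $\varphi,\psi$. We claim that the following holds for small $\eps$, independent of $\ell$ and $I$.

\smallskip\noindent
$(*)$ \emph{If $\dist(t',\gamma(I))\leq1$ and $U_I(t')\leq0$, then $t'\notin\gamma(I)$. If moreover $U_I(t')=0$, then $U_I'(t')$ is nonzero and $U_I$ decreases in the direction away from $\gamma(I)$.}
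\smallskip

Put $\nu=\min(|I|,1)+|I|/q$. In one period $\gamma$ spends a bounded amount of time in $[t'-3,t'+3]$, so $\Psi+|\Psi'|\leq C\nu$. Since $\gamma$ is periodic and $1$-Lipschitz, we have $\Psi\geq c\nu$. For the same reason, if $\varphi(t'-\gamma)$ reaches a value $v>0$ on $I$, then $\Phi\geq c(v)\nu$. Hence $\Phi\leq\eps\Psi$ forces $\sup_I\varphi(t'-\gamma)$ to be as small as we like when $\eps$ is small. Then $t'-\gamma$ has constant sign on $I$, and $|\varphi'|\geq M\varphi$ at these arguments, with $M$ as large as we like. If $U_I(t')=0$ we get
\[
|\Phi'|\geq M\Phi=M\eps\Psi>\eps|\Psi'|.
\]
This proves $(*)$. We fix $\eps$ from now on.

Let $U=U_{[0,q]}$ and $J=\{|t'|\leq\max\gamma+2\}$. The even function $U$ is positive on $\gamma(\R)$, and negative on the part of $J$ where $|t'|>\max\gamma+a$. By $(*)$ it has exactly two zeros $\pm b$ in $J$. They are simple, and $\max\gamma<b<\max\gamma+1$.

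\emph{Step 2: the ribbon.} Let $\Lambda(x,t')=\int_0^xu(t'-\gamma(\xi))\,d\xi$, and let $F_\ell(x,0,t)$ be the $1$-jet of $\Lambda(x,\cdot)$ at the point $\gamma(x)+2at/\pi$. Then
\[
F_\ell^*(dz'-s'dt')=u(2at/\pi)\,dx ,
\]
which is a positive multiple of $\cos t\,dx$ on a strip slightly wider than $P$. The map $F_\ell$ is an immersion, because $u'\neq0$ where $u=0$. It is injective, because by $(*)$ the functions $U_I$ and $U_I'$ do not vanish together at the points in question. It conjugates $x$-translation by $q$ to addition of the jet of $U$, which acts freely and properly on $J^1(J)$. So $F_\ell$ is a periodic embedding.

For $\ell\geq10$ and $|t'|\leq\ell-5$ the function $U$ is constant, and the ribbon consists of strands on which $x$-translation corresponds to $t'$-translation, up to sign. Over the two remaining end intervals the ribbon does not depend on $\ell$, up to translation. Extend $F_{10}$ to a periodic contact embedding of a neighborhood of $P$, equivariantly on these strands. Lengthening the strands gives extensions $A'_\ell$ of $F_\ell$ for all $\ell\geq10$. They are defined on the same neighborhood. They are injective, since this can be tested over each value of $t'$. On one period the coordinates $s',z'$ of $A'_\ell$, all its derivatives, and the inverse of its differential are bounded independently of $\ell$. After precomposing with a fixed $Z^s$ we may take the domain to be $V^+$.

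\emph{Step 3: placing the ribbon in $\V$.} Let $\delta>0$, and let $h:J\to(-\pi,\pi)$ be odd with $h'>0$ and $h(b)=\pi/2$. Then $m=\delta\cos(h)/U$ is smooth and positive. The contact embedding
\[
Q:\quad t=h(t'),\qquad z=mz',\qquad s=(m'z'+ms')/h'
\]
conjugates addition of the jet of $U$ to $x$-translation by $\delta$. We take $\ell$ large,
\[
\delta=b^{-2},\qquad h(t')=\frac\pi2\,\frac{\sin\omega t'}{\sin\omega b},\qquad \omega=\frac{\pi}{2(b+3)},
\]
and put $A=Q\circ A'_\ell$.

Write $e=b+3-|t'|\geq1$. With constants independent of $\ell$ we have
\[
h'\asymp \frac e{b^2},\qquad \frac{\cos h}{b-|t'|}\asymp\frac e{b^2},\qquad \frac U{b-|t'|}\asymp\frac1e ,
\]
and $h^{(j)}=O(b^{-2})$ for $j\geq2$. Moreover $U$ is constant except near the ends, where it is a translate of a fixed function. It follows that
\[
m\asymp (h')^2,\qquad |h^{(j)}|\leq C_jh',\qquad |m^{(j)}|\leq C_jm\qquad(j\geq1).
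\]
In the frames $(\partial_{t'}+s'\partial_{z'},\partial_{s'})$ and $(\partial_t+s\partial_z,\partial_s)$ the differential of $Q$ is triangular, with diagonal entries $h'$ and $m/h'$. Where $s',z'$ are bounded, its remaining entry and the derivatives of all its entries are $O(h')$. This gives (2) on one period, and hence everywhere. On one period $z$, $s$ and $dA$ are $O(1/b)$, and $|h|\leq\pi/2+O(b^{-2})$. This gives (3) for large $\ell$.

For (1), keep $\delta$ fixed and decrease $\ell$ to $0$. The conditions on $h$ are convex, so $h$ can be chosen to vary continuously. Rescale $x$ in the source so that the periods stay fixed. We get a path of embeddings $Q\circ F_\ell$ of the strip. At $\ell=0$ the embedding is a rescaling of $x$ combined with a reparametrization of $t$ fixing $\pm\pi/2$, and the latter can be deformed linearly to the identity. Now apply Giroux's lemma with parameters.
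\end{proof}

\subsection*{Keeping the geometry bounded}

A family of smooth functions, or of maps, is {\bf bounded} if each derivative is bounded uniformly in $x$ and in the family; for maps we mean derivatives of positive order. For embeddings we require the same of the inverses. For isotopies we also require that the generating Hamiltonians be bounded, and that the $(y,t)$-coordinates of the images stay in a compact subset of $\R\times(-\pi,\pi)$.

\begin{definition}
Let $\G(C)$ be the set of smooth $x$-periodic metrics on the contact planes of $V^+$ whose matrix $M$ in the frame $T,Y$ satisfies
\[
|M|\,|M^{-1}|\leq C,\qquad |\nabla M|\leq C|M| .
\]
A bounded family of contact embeddings $A:V^+\to V^-$ with periods $(p',p)$, which may vary with $A$, is {\bf admissible} if the following holds. On a fixed neighborhood of $P$, each $A$ is isotopic to some $L_G$ through contact embeddings into $\V$ with the same periods, and these isotopies and the maps $G$ form bounded families.
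\end{definition}

\begin{lemma}\label{lem_renormalize}
There are a constant $C_0$ and an admissible family with the following property. For every $g\in\G(C_0)$ with period $p\geq1$, the family contains an $A$ with periods $(p',p)$ such that $p'\geq1$ and $A^*g\in\G(C_0)$.
\end{lemma}

\begin{proof}
Let $g\in\G(C)$, where for now $C$ is arbitrary. We first make $g$ nearly conformal to $g_0$ along $P$. Normalize $g$ to have determinant one and mollify it. This gives a metric $\hat g$ which is conformal to $g$ up to a factor $1.1$ and has all derivatives bounded in terms of $C$. We pull $\hat g$ back by four maps in turn. All Hamiltonians below are cut off in the interior of $V^-$.

By \eqref{eqn_ham}, the Hamiltonian $\frac12c(x)\cos^2t$ near a boundary line of $P$ generates a time one map which fixes the line and acts along it by $T\mapsto T+cY$, $Y\mapsto Y$. So there is a contactomorphism $\Theta_1$ such that $T$ and $Y$ are orthogonal for $\Theta_1^*\hat g$ along both boundary lines.

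Let $w(x,t)=|T|^2/\operatorname{area}(T,Y)$ on $P$, computed with this metric. Consider a contactomorphism whose restriction to $P$ has the form $(x,t)\mapsto(G(x),h(x,t))$. It multiplies $\alpha$ by $G'\cos h/\cos t$, so it pulls $w$ back to
\[
w(G,h)\,\frac{h_t^2\cos t}{G'\cos h}.
\]
This equals $1$ if
\[
\int_{-\pi/2}^{h}\sqrt{\frac{w(G,\xi)}{\cos\xi}}\,d\xi=\sqrt{G'}\int_{-\pi/2}^{t}\frac{d\xi}{\sqrt{\cos\xi}} .
\]
Putting $h=t=\pi/2$ gives an equation $G'=\lambda(G)$ with $\lambda$ positive and periodic, which we solve for $G$. The displayed identity then defines $h$. It is smooth up to the boundary, since the square root singularities on the two sides match.

By \eqref{eqn_ham}, the Hamiltonian $y\,k(x,t)$ generates the field $-k\cos t\,\partial_t$ on $P$. Hence $(x,t)\mapsto(x,h(x,t))$ is the restriction of the time one map $\Theta_2$ of a time dependent Hamiltonian of this form. After pulling back by $L_G\Theta_2$ we have $w=1$, and $T,Y$ are still orthogonal on the boundary lines. Up to a scalar, the matrix of the metric on $P$ is now
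\[
\begin{pmatrix}1&v\\ v&1+v^2\end{pmatrix},
\]
where $v$ vanishes on the boundary lines.

Finally, the Hamiltonian $\frac12c(x,t)y^2$ generates a time one map $\Theta_3$ which fixes $P$ and acts along it by $T\mapsto T$, $Y\mapsto Y-c\cos^2t\,T$. Taking $c=v/\cos^2t$, cut off close to the boundary lines, we arrange that $|v|\leq1$.

Let $\Psi=\Theta_1L_G\Theta_2\Theta_3$. All the factors are bounded in terms of $C$. So there is a neighborhood of $P$, of size depending only on $C$, which $\Psi$ maps into $V^-$ and on which the matrix $M'$ of $\Psi^*g$ satisfies
\[
|M'|\,|M'^{-1}|\leq20,\qquad |\nabla M'|\leq C'|M'|,\qquad C'=C'(C).
\]
The map $\Psi$ has periods $(p_1,p)$, with $p_1$ bounded below in terms of $C$.

Take $\rho$ small in terms of $C$, and let $A_\rho$ be given by Lemma~\ref{lem_fold}. Choose $\nu\in[1,2]$ with $p_1/\nu\in\delta\Z$, and put
\[
A=\Psi\circ S_\nu\circ A_\rho .
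\]
It has periods $(p',p)$ with $p'\geq q\geq1$. If $D$ is the horizontal differential of $S_\nu A_\rho$, then the matrix of $A^*g$ is
\[
M''=D^{\mathsf T}\,(M'\circ S_\nu A_\rho)\,D .
\]
By parts (2) and (3) of Lemma~\ref{lem_fold}, its condition number is at most $80K^2$, and $|\nabla M''|\leq K'(1+\rho C')|M''|$ with $K'$ absolute. For $\rho\leq1/C'$ we conclude that $A^*g\in\G(C_0)$, where $C_0$ is an absolute constant.

Now take $C=C_0$ and fix $\rho$. The maps $A$ form a bounded family. To see that it is admissible, deform the $\Theta_i$ to the identity, and then use part (1) of Lemma~\ref{lem_fold}. The latter isotopy can be kept close to $P$ by composing with $Z^s$.
\end{proof}

\begin{lemma}\label{lem_collar}
For each member $A$ of an admissible family there is a periodic contactomorphism $\kappa$ of $V\setminus A(\Int V)$ which equals $\sigma$ near $\partial V$ and $A\sigma A^{-1}$ near $A(\partial V)$. These maps form a bounded family, and they move points by a uniformly bounded amount.
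\end{lemma}

\begin{proof}
Let $A_0=L_GZ^{s_0}$, where $s_0$ is a large constant. Precomposing with the flow $Z^s$ turns the given isotopy of germs into a bounded isotopy from $A_0$ to $A$ defined on all of $V^+$. Postcomposing with the flow pushes this isotopy into $V^-$, without changing its endpoints. Cutting off the Hamiltonians gives a contactomorphism $\Theta$, supported in $V^-$, with $\Theta A_0=A$ near $V$. After conjugating by $\Theta$ it suffices to treat $A_0$.

Since $\sigma$ commutes with $Z^s$, we have $A_0\sigma A_0^{-1}=L_G\sigma L_G^{-1}$. Since $\sigma$ commutes with $x$-translations, this map depends only on the periodic function $\lambda=G'\circ G^{-1}$. Interpolating linearly between $1$ and $\lambda$ gives a bounded periodic isotopy from $\sigma$ to $A_0\sigma A_0^{-1}$ near the surface $A_0(\partial V)$. For large $s_0$ it stays in $V^-$, and it stays a definite distance away from $P$.

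Extend this isotopy by cutting off its Hamiltonians. We get a contactomorphism $\Xi$, supported in $\Int V\setminus P$, with $\Xi\sigma=A_0\sigma A_0^{-1}$ near $A_0(\partial V)$. The map $\kappa=\Xi\sigma$ preserves $\partial V$ and $A_0(\partial V)$, and hence the region between them. Its displacement is bounded because that of $\sigma$ is and the isotopies have bounded speed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_extension}]
Start with $g_0$ and $p_0=1$. Lemma~\ref{lem_renormalize} gives embeddings $A_k$ with periods $(p_{k+1},p_k)$ and metrics $g_{k+1}=A_k^*g_k\in\G(C_0)$. Let
\[
e_k=A_0\circ\cdots\circ A_{k-1}:\ V^+/p_k\Z\longrightarrow V^+/\Z ,
\]
with $e_0=\id$, so that $e_k^*g_0=g_k$. The solid tori $N_k=e_k(V/p_k\Z)$ are nested. Let $S$ be their intersection. Let $\kappa_k$ be the map given by Lemma~\ref{lem_collar} for $A_k$, and define
\[
f=e_k\kappa_ke_k^{-1}\ \text{ on }N_k\setminus\Int N_{k+1},\qquad f=\id\ \text{ on }S .
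\]
Near $\partial N_k$ both of the relevant formulas equal $e_k\sigma e_k^{-1}$. So $f$ is a bijection, it is a contactomorphism off $S$, and it equals $\sigma$ near $\partial N_0$.

A metric in $\G(C_0)$ is comparable to $r^2g_0$, where $r$ changes by a bounded factor over bounded distances. The $\kappa_k$ are bounded and have bounded displacement. Hence the horizontal differentials of $f$ and $f^{-1}$ are bounded off $S$, independently of $k$.

Let $p\in N_k\setminus N_{k+1}$, and let $r$ be the scale factor of $g_k$ at $e_k^{-1}(p)$. Then $d(f(p),p)\leq Cr$. On the other hand $e_k^{-1}(S)\subset A_k(V^-)$, so $e_k^{-1}(p)$ lies at a definite distance from both $e_k^{-1}(S)$ and $\partial V^+$. Thus $d(p,S)\geq cr$, and so
\[
d(f(p),p)\leq C\,d(p,S).
\]
The same holds for $f^{-1}$. Therefore both maps have bounded pointwise Lipschitz constants at the points of $S$ too.
\end{proof}

\section{Approximation of homeomorphisms}

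In this section we prove Theorem~\ref{thm_reduction}, and deduce the remaining results. Until the last subsection we assume $(\mathrm O_n)$.

\subsection*{Local approximation}

We use two results of Borman, Eliashberg and Murphy \cite[Theorems 1.1 and 1.2]{BEM}; for the three-dimensional case see also \cite{Eli}.
\begin{enumerate}
\item[(E)] An almost contact structure which is contact near a closed set $A$ is homotopic, relative to a neighborhood of $A$, to a contact structure.
\item[(U)] Suppose that the complement of $A$ is connected and contains a disk which is overtwisted for two contact structures. If these are homotopic as almost contact structures relative to neighborhoods of $A$ and of the disk, then they are homotopic through contact structures relative to a neighborhood of $A$.
\end{enumerate}

\begin{proposition}\label{prop_local}
Let $\psi_t$ be a compactly supported smooth isotopy of $\H_n$ with $\psi_0=\id$. Then $\psi_1$ is a uniform limit of compactly supported $\LIP$ homeomorphisms.
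\end{proposition}

\begin{proof}
Fix $\eps>0$. Choose finite families $\B_1,\dots,\B_m$ of open Euclidean balls of diameter less than $\eps$, with $m$ depending only on $n$, as follows. The balls in each family have disjoint closures, and the concentric closed balls of half the radius cover a compact neighborhood $C$ of the support of the isotopy. Let $D_j$ be the union of the half size balls from $\B_j$. Choose a finite set $F$ which meets the interior of every half size ball.

Precompose $\psi_t$ with an isotopy supported in tiny balls about the points of $F$, so that near each of these points $\psi_t$ is a left translation. This changes $\psi_1$ by as little as we like. The contact structures $\xi_t=\psi_t^*\ker\theta$ are now standard near $F$ and near the complement of $\Int C$.

Insert a rescaled copy of $\mathcal Y$ at each point of $F$. This produces a smooth manifold $M$ with contact structures $\xi_t'$, and a homeomorphism $s:M\to\H_n$ which is $\LIP$ from $\xi'_t$ to $\xi_t$ for every $t$. We use $s$ to identify subsets of $M$ and $\H_n$. Let $A_0$ be the union of the complement of $\Int C$ with the inserted pieces. The $\xi_t'$ agree near $A_0$, and each of our balls contains an overtwisted disk lying in $A_0$. Put $A_j=A_{j-1}\cup D_j$, so that $A_m=M$.

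We construct contact structures $\zeta_j$, starting from $\zeta_0=\xi_0'$, such that $\zeta_j$ is homotopic to $\xi'_1$ as an almost contact structure, relative to a neighborhood of $A_j$. Let $\eta_t$ be such a homotopy from $\zeta_{j-1}$ to $\xi_1'$. Let $\chi:M\to[0,1]$ be smooth, equal to $1$ near $D_j$, and compactly supported in the union of $\B_j$. The almost contact structure $p\mapsto\eta_{\chi(p)}(p)$ equals $\xi_1'$ near $A_j$, and equals $\zeta_{j-1}$ outside the support of $\chi$. By (E) we can deform it to a contact structure $\zeta_j$, by a homotopy which is fixed near $A_j$ and compactly supported in the union of $\B_j$. Then $\zeta_j$ has the required property.

In each ball of $\B_j$ the structures $\zeta_{j-1}$ and $\zeta_j$ satisfy the hypothesis of (U), relative to a neighborhood of the boundary. By Gray's theorem, a diffeomorphism supported in these balls carries $\zeta_{j-1}$ to $\zeta_j$. Composing over $j$ gives a contactomorphism $\varphi:(M,\xi_0')\to(M,\xi_1')$ which moves points by less than $m\eps$. Then $\psi_1s\varphi s^{-1}$ is $\LIP$, and it is close to $\psi_1$.
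\end{proof}

Call an embedding {\bf allowable} if it preserves orientation or if $n$ is even.

\begin{corollary}\label{cor_local}
An allowable topological embedding into $\H_n$ of a neighborhood of a closed Euclidean ball in $\H_n$ is, on that ball, a uniform limit of $\LIP$ homeomorphisms of $\H_n$.
\end{corollary}

\begin{proof}
When $n$ is even, $\H_n$ has a graded automorphism of negative determinant, so we may assume that orientation is preserved. The embedding can be approximated on the ball by smooth embeddings, by \cite{Moi,Mun} in dimension three and by \cite[Essays I and IV]{KS} in dimensions at least five. An orientation preserving smooth embedding of a closed ball is the restriction of the time one map of a compactly supported isotopy. Now apply Proposition~\ref{prop_local}.
\end{proof}

\subsection*{Gluing the approximations}

\begin{lemma}\label{lem_glue}
Let $h:M\to M'$ be an allowable homeomorphism between $\CAT$ Heisenberg manifolds which is $\CAT$ near a closed set $C$. Let $D'\subset M$ be a closed Euclidean ball in a chart, such that $h(D')$ lies in a chart, and let $D\subset\Int D'$ be compact. Then $h$ is a uniform limit of homeomorphisms which are $\CAT$ near $C\cup D$, and which agree with $h$ near $C$ and outside $D'$.
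\end{lemma}

\begin{proof}
We work in the charts. Choose a compact $D''$ with $D\subset\Int D''$ and $D''\subset\Int D'$. Choose a closed neighborhood $C'$ of $C$ near which $h$ is $\CAT$. By Corollary~\ref{cor_local} there are $\LIP$ homeomorphisms $g_i$ of $\H_n$ converging to $h$ on $D'$. Then $g_i^{-1}h\to\id$ uniformly on compact subsets of $\Int D'$, and these maps are $\CAT$ on a fixed neighborhood of $C'\cap D''$.

By Theorem~\ref{thm_deformation} there are $\CAT$ homeomorphisms $u_i\to\id$ with $u_i=g_i^{-1}h$ near $C'\cap D''$. The topological embeddings $k_i=h^{-1}g_iu_i$ of $D''$ converge to the identity, and equal it on $C'\cap D''$. By the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}, for large $i$ there are homeomorphisms $k_i'\to\id$ of $M$ which equal $k_i$ near $D$, and which are the identity near $C$ and outside $D''$. The homeomorphisms $hk_i'$ equal $g_iu_i$ near $D$ and $h$ near $C$, as required.
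\end{proof}

\subsection*{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm_reduction}]
Assume $(\mathrm O_n)$. For part (2), cover $M$ by compact sets $D_i\subset\Int D_i'$ as in Lemma~\ref{lem_glue}, with $\{D_i'\}$ locally finite. Apply the lemma repeatedly, using $C\cup D_1\cup\dots\cup D_{i-1}$ as the closed set at step $i$. If the errors are chosen small enough, then the images of the $D_i'$ remain in their charts, and the maps and their inverses are locally eventually constant. The limit is the required $h'$.

For part (1), recall that a manifold is a finite union of open sets, each of which embeds in Euclidean space of the same dimension. When $n$ is odd we choose these embeddings to preserve orientation. By induction it suffices to treat a union $O\cup U$ of two open sets which have $\CAT$ Heisenberg structures, with compatible orientations if $n$ is odd.

By part (2) there is a homeomorphism $k$ of $W=O\cap U$ which is $\CAT$ from the structure of $O$ to that of $U$, and which moves each point by less than half its distance to the complement of $W$. Extend $k$ by the identity to a homeomorphism of $U$. The pullback by $k$ of the structure of $U$ agrees on $W$ with the structure of $O$, so the two together give a structure on $O\cup U$.

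Conversely, by \cite{BEM} there is an overtwisted contact structure on $\R^{2n+1}$ which is standard outside a compact set. Let $\mathcal Y$ be the resulting contact manifold. Apply part (2) to the identity map $\mathcal Y\to\H_n$, with $C$ the complement of a large open ball. This gives $(\mathrm O_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_smoothing}]
The theorem follows from Theorem~\ref{thm_reduction}, since we proved $(\mathrm O_1)$ in Section~\ref{sec_ball}. An oriented $3$-manifold can be smoothed \cite{Moi,Mun}. It is then parallelizable, so it has a positive contact structure by (E). Part (2) of the theorem, applied to the identity map, gives the first two assertions of the corollary. The last one follows because a locally bilipschitz homeomorphism between compact metric spaces is bilipschitz.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_simple}]
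By \cite{BS,HK}, the quasi-isometry group of the complex hyperbolic plane is the group $G$ of $\QC$ homeomorphisms of the standard contact sphere $S^3=\H_1\cup\{\infty\}$. Call an element {\bf small} if it is the identity on some open set.

We first show that the small elements generate $G$. Any $g\in G$ preserves orientation, so it is topologically isotopic to the identity \cite{Fis}. Subdivide the isotopy, and approximate the intermediate homeomorphisms using Theorem~\ref{thm_main}. This writes $g$ as a product of elements of $G$ which are as close to the identity as we like. By Theorem~\ref{thm_deformation}, such an element agrees on a ball with a small element, and so it is a product of two small elements.

The rest is Anderson's argument \cite{And}. Let $u$ be small. After conjugating by a M\"obius transformation, we may assume that $u$ is supported in $\{1<|p|<2\}$. Let $\rho$ be a compactly supported contactomorphism of $\H_1$ which equals $\delta_{1/2}$ on $\{|p|\leq2\}$. The maps $\rho^ku\rho^{-k}$, $k\geq0$, have disjoint supports and the same dilatation. Their product $v$ belongs to $G$, and $u=[v,\rho]$.

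Let $N\subset G$ be a normal subgroup containing some $w\neq\id$, and choose a ball $B$ disjoint from $w(B)$. After another conjugation, $v$ and $\rho$ are supported in $B$. Then
\[
u=[v,\rho]=[[v,w],\rho]\in N .
\]
Thus $N$ contains every small element, and $N=G$.
\end{proof}

\end{document}
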